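\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rmrk}[theorem]{Remark}

\newcommand\A{\mathcal{A}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\PP{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[A uniform expansion for the resonance arrangement]{A uniform expansion for the Betti numbers of the resonance arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

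\begin{abstract}
K\"uhne proved that for fixed $i$ the Betti number $b_i(\A_n)$ of the resonance arrangement is a finite combination of Stirling numbers. We give an expansion of $b_i(\A_n)$ that holds uniformly in all degrees $i<n$. Its coefficients are polynomials in $i$, and its relative error is $O(\beta^n)$ for any prescribed $\beta>1/2$. We compute the first three terms and obtain a three-term asymptotic formula for the number of chambers. The best relative error known before was $O(n^{-C})$ for every fixed $C$.

The proof describes the $0/1$-vectors in the span of $n-1$ random $0/1$-vectors outside an event of probability $(1/2+o(1))^n$. This also settles the Kalai--Linial--Odlyzko conjecture, and it gives the second terms in the number of threshold functions and in the singularity probability of a random sign matrix.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Resonance Arrangement}
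We study the following arrangement and its numerical invariants.

\begin{defn}
The \emph{resonance arrangement} $\A_n$ consists of the hyperplanes $x^\perp\subset\R^n$ with $x\in\{0,1\}^n\setminus\{0\}$. Its \emph{Betti numbers} $b_i(\A_n)$ are given by its characteristic polynomial
\[
\chi(\A_n;t):=\sum_{S\subseteq\A_n}(-1)^{|S|}t^{\dim\bigcap S}=\sum_{i=0}^n(-1)^ib_i(\A_n)t^{n-i}.
\]
\end{defn}

K\"uhne showed that there are constants $c_{i,k}$ such that
\begin{equation}\label{eq:kuehne}
b_i(\A_n)=\sum_{k=1}^{2^i}c_{i,k}S(n+1,k),\qquad c_{i,k}\le\binom{2^i-1}{k-1}\frac{(k-1)!}{i!},
\end{equation}
where $S(n,k)$ is the Stirling number of the second kind, and he found them for $i\le3$~\cite{Kue20}. Proudfoot and Ramos gave a categorical explanation for the shape of this formula~\cite{PR20}, and Chroman and Singhal computed the case $i=4$~\cite{CS21}. Recently, Zuev and Bludov determined the two leading terms of $b_i(\A_n)$ for every fixed $i$~\cite{ZB26}.

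The number of terms in \eqref{eq:kuehne} is exponential in $i$, and the largest Betti numbers are those with $i$ close to $n$. Our main result is an expansion whose length and error term do not depend on $i$.

\begin{theorem}\label{thm:main}
There are polynomials $P_\gamma$ with rational coefficients, indexed by $\gamma\in(\frac12,1]$, with the following property. For every $\beta\in(\frac12,1)$ only finitely many $P_\gamma$ with $\gamma\ge\beta$ are non-zero, and for all $0\le i<n$,
\[
b_i(\A_n)=\frac{2^{in}}{i!}\Big(\sum_{\gamma\ge\beta}P_\gamma(i)\gamma^n+O(\beta^n)\Big).
\]
The implied constant depends only on $\beta$.
\end{theorem}

The polynomials are defined by the finite sum \eqref{eq:P}. We evaluate the first three.

\begin{theorem}\label{thm:explicit}
The only non-zero $P_\gamma$ with $\gamma>9/16$ are $P_1=1$ and
\[
P_{3/4}(i)=-\frac{i(i-1)(i+2)}8,\qquad
P_{5/8}(i)=\frac{15}4\binom i3+\frac12\binom i4-\frac53\binom i5 .
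\]
\end{theorem}

For fixed $i$, the term $P_{3/4}$ is the one found in~\cite{ZB26}. Theorem~\ref{thm:main} also replaces the inequality in \eqref{eq:kuehne} by an identity for the upper half of the indices $k$. K\"uhne's bound is its summand $j=2^i$.

\begin{coro}\label{cor:stirling}
For $i\ge1$ and $2^{i-1}<k\le2^i$ we have
\[
c_{i,k}=\frac{(k-1)!}{i!}\sum_{j=k}^{2^i}\binom{j-1}{k-1}P_{j/2^i}(i).
\]
\end{coro}

\begin{exmp}
We get $c_{3,6}=20(21-\frac{15}4)=345$ and $c_{3,5}=4(35-\frac{75}4+\frac{15}4)=80$, as in~\cite{Kue20}. For $i=4$ we get $48\,b_4(\A_n)=2\cdot16^n-18\cdot12^n+31\cdot10^n+O(9^n)$, as in~\cite{CS21}.
\end{exmp}

\subsection{Chambers and Random Spans}
By Zaslavsky's theorem~\cite{Zas75}, the number of chambers of $\A_n$ is $R_n=\sum_ib_i(\A_n)$. This number also counts maximal unbalanced families~\cite{BTDWW12}. It has been computed for $n\le9$~\cite{BEK23,CS21}, and it is closely related to the number $T_n$ of threshold functions on $\{0,1\}^n$~\cite{GMP21}.

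Lower bounds for $R_n$ and $T_n$ come from a question of Kalai, Linial and Odlyzko. Let $p(r,n)$ be the probability that the span of $r$ independent uniform vectors $v_1,\dots,v_r\in\{\pm1\}^n$ contains a sign vector other than the $\pm v_j$. Their conjecture is that $p(r,n)\sim4\binom r3(3/4)^n$ for $3\le r\le n-1$. Odlyzko proved this for $r\le n-10n/\ln n$~\cite{Odl88}, and Kahn, Koml\'os and Szemer\'edi for $r\le n-C$ with a large constant $C$~\cite{KKS95}. The chambers are governed by the last case $r=n-1$. There Xie recently proved $p(n-1,n)=O(n^{-C})$ for every fixed $C$ and deduced the leading term of $T_n$ with this relative error~\cite{Xie26}. His theorem gives the leading terms of $R_n$ and of all $b_i(\A_n)$ with the same error. We identify the true size of the correction.

\begin{coro}\label{cor:chambers}
Both $b_n(\A_n)$ and $R_n/2$ have the expansion of Theorem~\ref{thm:main} for $i=n-1$. In particular,
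\[
R_n=\frac{2^{n^2-n+1}}{(n-1)!}\Big(1-\frac{(n^2-1)(n-2)}8\big(\tfrac34\big)^n+P_{5/8}(n-1)\big(\tfrac58\big)^n+O\big((\tfrac47)^n\big)\Big).
\]
\end{coro}

Most of our work goes into the next theorem. Its base $1/2$ is optimal, since $a_1=0$ has probability $2^{-n}$.

\begin{theorem}\label{thm:span}
Let $i<n$, let $a_1,\dots,a_i$ be independent and uniform in $\{0,1\}^n$, and put $a_0=0$. Outside an event of probability at most $2^{-n+o(n)}$, uniformly in $i$, the following holds. The vectors $a_1,\dots,a_i$ are linearly independent, and every $0/1$-vector in their span equals $\sum_{k=0}^iw_ka_k$ for some $w\in\{0,\pm1\}^{i+1}$ with coordinate sum $1$ and at most seven non-zero entries.
\end{theorem}

\begin{coro}\label{cor:signs}
\leavevmode
\begin{enumerate}[(i)]
\item For $3\le r\le n-1$ we have $p(r,n)=4\binom r3(3/4)^n+O(n^5(5/8)^n)$.
\item The number of threshold functions is
\[
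T_n=2\binom{2^n-1}n\Big(1-\tfrac34\tbinom n3\big(\tfrac34\big)^n+\big(\tfrac52\tbinom n4-\tfrac53\tbinom n5\big)\big(\tfrac58\big)^n+O\big((\tfrac47)^n\big)\Big).
\]
\item A uniform $n\times n$ sign matrix is singular with probability
\[
4\tbinom n2\big(\tfrac12\big)^n+16\tbinom n4\big(\tfrac38\big)^n+O(3^{-n}).
\]
\end{enumerate}
\end{coro}

The exponential rate in (iii) is due to Tikhomirov~\cite{Tik20}. Hu, Song and Wu obtained the first term with error $O(n^{1+\eps}2^{-n})$~\cite{HSW26}. The second term was predicted by Arratia and DeSalvo~\cite{AD13}.

\begin{rmrk}
Irmatov has claimed the asymptotic formula in (i)~\cite{Irm24}, but the argument is regarded as incomplete, cf.~\cite{Xie26}. It relies on the inequality $T_n\ge2\binom{2^n-1}n(1-O(n^22^{-n}))$, which is incompatible with (ii).
\end{rmrk}

The proof of Theorem~\ref{thm:span} starts from an idea of Xie~\cite{Xie26}: an unexpected vector in the span forces an integer matrix to have a large cokernel. As in the work of Nguyen and Wood~\cite{NW22}, only divisors of one determinant then need to be examined. Our new ingredients are an anticoncentration bound with the optimal exponential rate for all moduli at once (Proposition~\ref{prop:kernel}) and the resulting exponential tail bound for the exponent of the cokernel (Proposition~\ref{prop:order}). The former adapts Tikhomirov's inversion of randomness~\cite{Tik20} to the torus, together with the least common denominator of Rudelson and Vershynin~\cite{RV08} and the steep vectors of Litvak and Tikhomirov~\cite{LT22}. High Fourier moments were used for inversion of randomness over $\R$ in~\cite{HSW26}. We borrow these ideas but use none of the theorems of these papers.

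Section~\ref{sec:forms} collects the classical facts that we need. We study kernels on the torus in Section~\ref{sec:kernels} and prove Theorem~\ref{thm:span} in Section~\ref{sec:span}. Theorems~\ref{thm:main} and~\ref{thm:explicit} follow in Sections~\ref{sec:main} and~\ref{sec:explicit}, and Corollary~\ref{cor:signs} in Section~\ref{sec:signs}.

\section{Linear Forms on the Cube}\label{sec:forms}

The letter $X$ denotes a uniform $0/1$-vector of the appropriate length, and $\PP_X$ is probability over $X$ alone. A \emph{random matrix} has independent uniform entries in $\{0,1\}$. We use the following standard facts.
\begin{enumerate}[(F1)]
\item For finite $B\subset\R$, a $d$-dimensional subspace of $\R^m$ contains at most $|B|^d$ points of $B^m$, since it projects injectively to some $d$ coordinates.
\item If $s$ coordinates of $y\in\R^m$ have absolute value at least $b>0$, then $X\cdot y$ lies in a given interval of length less than $b$ with probability at most $\binom s{\lfloor s/2\rfloor}2^{-s}\le s^{-1/2}$~\cite{Erd45}.
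\item A family of $H$ affine functions on $\R^d$ has at most $(2H+1)^d$ sign vectors.
\item The number $\tau(q)$ of divisors of $q$ is $q^{o(1)}$.
\item For all $k$ and $t$, every sufficiently large family of $t$-element sets contains a \emph{sunflower} of $k$ sets, that is, $k$ sets whose pairwise intersections all equal one set, the \emph{core}~\cite{ER60}.
\end{enumerate}

Let $\T=\R/\Z$. For $u\in\T^m$ we write $\|u\|$ for its Euclidean distance to $0$, $\ord u$ for its possibly infinite order, and $\supp u$ for the set of its non-zero coordinates. Put $\mathrm e(t)=\exp(2\pi\sqrt{-1}\,t)$ and $\varphi(u)=\E\,\mathrm e(X\cdot u)$. Then
\begin{equation}\label{eq:phi}
|\varphi(u)|=\prod_j|\cos\pi u_j|\le\exp(-\|u\|^2).
\end{equation}
The Fej\'er kernel $F_Q(t)=\sum_{|k|<Q}(1-|k|/Q)\mathrm e(kt)=\sin^2(\pi Qt)/(Q\sin^2\pi t)$ is non-negative, and it is at least $4Q/\pi^2$ when $\|t\|\le1/(2Q)$.

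\begin{defn}
The \emph{torus kernel} of an integer matrix $M$ with $m$ columns is the group $K(M):=\{u\in\T^m\mid Mu=0\}$.
\end{defn}

If $M$ is square and non-singular, then $|K(M)|=|\det M|$. We will exclude points from $K(M)$ by comparing volumes.

\begin{lemm}\label{lem:volume}
Let $M$ be a random $N\times m$ matrix, let $Z\subseteq\T^m$ be a fixed Borel set, and let $t,p,V>0$. Consider the set of $z\in Z$ such that $\PP_X(\|X\cdot z\|\le t)\le p$ and $\|x\cdot z\|\le t$ for all rows $x$ of $M$. This set has volume at least $V$ with probability at most $\vol(Z)p^N/V$.
\end{lemm}
\begin{proof}
By Fubini's theorem its expected volume is at most $\vol(Z)p^N$.
\end{proof}

\section{Kernels on the Torus}\label{sec:kernels}

Fix $\eps\in(0,\frac1{10})$ and let $m$ be large in terms of $\eps$. We set
\[
\ell=\log_2m,\qquad s=\lceil m^{1/3}\rceil,\qquad\kappa=\lceil m/\ell\rceil,\qquad D=D_m=2^{\lfloor(1-\eps)m\rfloor}.
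\]

\begin{prop}\label{prop:kernel}
Let $M$ be a random matrix with $m$ columns and at least $m-2$ rows. With probability at least $1-m^{-m/11}$ the following statements hold.
\begin{enumerate}[(i)]
\item If $u\in K(M)$ and every non-zero multiple of $u$ has at least $s$ non-zero coordinates, then
\begin{equation}\label{eq:regular}
\PP_X(X\cdot u=0)\le\frac{64}{\min(\ord u,D)}.
\end{equation}
\item If $\lambda\in\Z^m$ has at least $s$ non-zero coordinates and $M\lambda=0$, then $\max_j|\lambda_j|\ge D/m$.
\end{enumerate}
\end{prop}

Additional rows only shrink the kernel, so we assume in the proof that $M$ has exactly $m-2$ rows. We call $u\in\T^m$ \emph{$q$-spread} if $\|ku\|\ge\ell^2$ for all integers $0<k<q$. We call it \emph{short} if $\|u\|<\ell^2$ and $|\supp u|\ge s$. The plan is to show that spread elements of $K(M)$ are anticoncentrated and that short elements have spread multiples.

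\begin{lemm}\label{lem:fourier}
For an integer $1\le Q\le D$, let $\Omega_Q$ be the set of $u\in\T^m$ with $\E F_Q(X\cdot u)\ge3$ and $\|ku\|\ge\ell^2/2$ for all $0<k<Q$. Then $\vol\Omega_Q\le2^{1-m\ell^2}$.
\end{lemm}
\begin{proof}
Write $u=(u',u'')$, where $u'$ has $m'=\lceil\eps m/2\rceil$ coordinates and $u''$ has $m''=m-m'$. Put $\eta=2^{-\ell^3}$ and
\[
\Lambda(u')=\{0<k<Q\mid|\varphi(ku')|>\eta\}.
\]

We first show that $\Lambda(u')$ is almost always small. Fix an integer $h$ with $h^{\eps/4}\ge8$ and let $r=\lceil\ell^2\rceil$. Call a set of integers \emph{dissociated} if it satisfies no non-trivial linear relation with integer coefficients in $[-h,h]$. The function $\cos^{2h}\pi t$ is a trigonometric polynomial of degree $h$ with constant term $\binom{2h}h4^{-h}\le h^{-1/2}$. For dissociated $k_1,\dots,k_r$ we therefore have
\[
\int\prod_{a=1}^r|\varphi(k_au')|^{2h}\,du'=\Big(\tbinom{2h}h4^{-h}\Big)^{rm'}\le8^{-rm}.
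\]
By Markov's inequality, the $u'$ for which $\Lambda(u')$ contains $r$ dissociated elements have volume at most $(2^m\eta^{-2h}8^{-m})^r\le2^{-m\ell^2}$.

Fix any other $u'$, and take a maximal dissociated subset $\{k_a\}$ of $\Lambda(u')$. Every $k\in\Lambda(u')$ satisfies $ck=\sum_ac_ak_a$ with integers $1\le c\le h$ and $|c_a|\le h$. Hence $|\Lambda(u')|\le h(2h+1)^r=2^{O(\ell^2)}$. Now consider
\[
\E F_Q(X\cdot u)=\sum_{|k|<Q}(1-|k|/Q)\varphi(ku')\varphi(ku'').
\]
The term $k=0$ equals $1$. If $u\in\Omega_Q$, the terms with $|k|\in\Lambda(u')$ contribute at most $2^{O(\ell^2)}\exp(-\ell^4/4)<1$ by \eqref{eq:phi}. The other terms form a real function $g(u'')=\sum_{|k|<Q}\alpha_k\varphi(ku'')$ with $|\alpha_k|\le\eta$, and $u\in\Omega_Q$ forces $g(u'')\ge1$.

Let $t=2\lfloor\eps m/8\rfloor$, and let $Y_1,\dots,Y_t$ be independent and uniform in $\{0,1\}^{m''}$. Let $\nu$ be the number of $Y_a$ that lie in the span of their predecessors. Expanding the power and using (F1) gives
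\[
\int g^t\,du''\le\eta^t\,\E\,\#\Big\{k\in\Z^t\Bigm||k_a|<Q,\ \sum_ak_aY_a=0\Big\}\le\eta^t\,\E(2Q)^\nu.
\]
Again by (F1), each $Y_a$ lies in the span of its predecessors with conditional probability at most $2^{t-m''}$. Since $2Q\cdot2^{t-m''}\le4\cdot2^{-\eps m/4}$, we get $\E(2Q)^\nu\le(1+4\cdot2^{-\eps m/4})^t\le2$. As $t$ is even, the set $\{g\ge1\}$ has volume at most $2\eta^t\le2^{-m\ell^2}$.
\end{proof}

\begin{lemm}\label{lem:spread}
With probability at least $1-m^{-m}$, for every integer $1\le q\le D$, every $q$-spread $u\in K(M)$ and every $t\ge1/q$ we have $\PP_X(\|X\cdot u\|\le t)\le64t$.
\end{lemm}
\begin{proof}
If the bound fails for $u$, then some power of two $Q\le q$ satisfies $\PP_X(\|X\cdot u\|\le1/Q)>32/Q$. Take the least such $Q$. Then $Q\ge64$ and $\PP_X(\|X\cdot u\|\le2/Q)\le64/Q$.

Let $z=u+\xi$ with all $|\xi_j|\le1/(2Qm)$, so that $|x\cdot\xi|\le1/(2Q)$ for all $x\in\{0,1\}^m$. We have $\|kz\|\ge\ell^2/2$ for $0<k<Q$ and
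\[
\E F_{Q/4}(X\cdot z)\ge\frac Q{\pi^2}\,\PP_X(\|X\cdot z\|\le2/Q)\ge\frac{32}{\pi^2}>3.
\]
Thus $z\in\Omega_{Q/4}$. Moreover $\PP_X(\|X\cdot z\|\le1/Q)\le64/Q$, and $\|x\cdot z\|\le1/Q$ for all rows $x$ of $M$. These points $z$ fill a box of volume $(Qm)^{-m}$. By Lemmas~\ref{lem:volume} and~\ref{lem:fourier}, a given $Q$ occurs with probability at most
\[
2^{1-m\ell^2}(64/Q)^{m-2}(Qm)^m=2^{-m\ell^2+O(m\ell)}.
\]
There are at most $m$ values of $Q$.
\end{proof}

For $u\in\T^m$ let $u_1^*\ge\dots\ge u_m^*$ be the numbers $\|u_j\|$ in decreasing order.

\begin{lemm}\label{lem:steep}
With probability at least $1-m^{-m/10}$, every short $u\in K(M)$ satisfies $u_\kappa^*\ge m^{-2}u_s^*$.
\end{lemm}
\begin{proof}
Let $u\in\T^m$ be short with $b:=u_s^*>m^2u_\kappa^*$, and let $y\in[-\frac12,\frac12]^m$ represent it. Let $S$ index the $s$ largest coordinates of $y$ in absolute value, and $S'$ the next $\kappa-s$. Define $y'$ as follows: keep the coordinates in $S$, round those in $S'$ to $z_jb/m^2$ with integers $|z_j|\le m^2$, and replace the others by zero. Then $|x\cdot(y-y')|\le b/m$ on the cube. If $u\in K(M)$, all rows of $M$ lie in
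\[
\Gamma=\{x\in\{0,1\}^m\mid\|x\cdot y'\|\le b/m\}.
\]

If $X\in\Gamma$, then $X\cdot y$ is within $2b/m$ of an integer. By Chebyshev's inequality, $X\cdot y$ differs from its mean by more than $\ell^2s^{1/6}$ with probability at most $s^{-1/3}$. Applying (F2) at each of the remaining integers gives
\[
\PP_X(X\in\Gamma)\le s^{-1/3}+(2\ell^2s^{1/6}+2)s^{-1/2}\le3\ell^2m^{-1/9}.
\]

It remains to count the sets $\Gamma$ that arise. There are at most $3^m(2m^2+1)^\kappa=2^{O(m)}$ choices for $S$, $S'$ and the $z_j$. Given these, $\Gamma$ is determined by the signs of the affine functions
\[
(y_S,b)\longmapsto x_S\cdot y_S+zb/m^2\pm b/m-c
\]
on $\R^{s+1}$, where $x_S\in\{0,1\}^S$ and $z,c$ are integers with $|z|\le m^3$ and $|c|\le m$. By (F3) there are $2^{O(s^2)}=2^{o(m)}$ sign vectors. The failure probability is thus at most $2^{O(m)}(3\ell^2m^{-1/9})^{m-2}\le m^{-m/10}$.
\end{proof}

\begin{lemm}\label{lem:short}
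With probability at least $1-2m^{-m/10}$, every short element of $K(M)$ has a $D$-spread integer multiple.
\end{lemm}
\begin{proof}
Assume the conclusions of Lemmas~\ref{lem:spread} and~\ref{lem:steep}, and let $y\in K(M)$ be short. The numbers $y_s^*,\dots,y_\kappa^*$ are covered by $\lceil2\ell\rceil$ intervals of the form $[a,2a]$. So for some $a>0$ there is a set $I$ of at least $m/(4\ell^2)$ indices with $a\le\|y_j\|\le2a$, while at most $\kappa$ indices have $\|y_j\|>2a$.

Put $\sigma=2\ell^3/\sqrt m$. From $\|y\|<\ell^2$ we get $a\le\sigma$. Choose a positive integer $\theta$ with $\sigma\le\theta a\le2\sigma$ and let $u=\theta y\in K(M)$. For $1\le k\le1/(8\sigma)$ and $j\in I$ we have $\sigma\le k\theta\|y_j\|\le\frac12$, and therefore $\|ku\|\ge\sigma\sqrt{|I|}\ge\ell^2$. Suppose that $u$ is not $D$-spread, and let $q<D$ be the least positive integer with $\|qu\|<\ell^2$. Then $q>1/(8\sigma)$ and $u$ is $q$-spread.

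Let $\delta=1/(q\ell\sqrt m)$ and $z=u+\xi$, where $\xi$ is uniform in $[-\delta,\delta]^m$. At most $\kappa$ indices have $\|z_j\|>5\sigma$. Since $\|qz\|\le2\ell^2$, at most $m/\ell^2\le\kappa$ indices have $\|qz_j\|>\sigma$. Hence $z$ lies in
\[
Z_q=\{z\in\T^m\mid\|z_j\|\le5\sigma\text{ and }\|qz_j\|\le\sigma\text{ for all but at most }2\kappa\text{ indices }j\}.
\]
The two conditions on one coordinate define a set of measure at most $(10\sigma q+2)\cdot2\sigma/q\le52\sigma^2$. Thus
\[
\vol Z_q\le2^m(52\sigma^2)^{m-2\kappa}=m^{-m+o(m)}.
\]

Hoeffding's inequality gives $\PP_\xi(|x\cdot\xi|>k/q)\le2\exp(-k^2\ell^2/2)$ for every $x\in\{0,1\}^m$ and $k\ge1$. So with probability at least $3/4$ over $\xi$, all rows $x$ of $M$ satisfy $\|x\cdot z\|\le1/q$. Together with Lemma~\ref{lem:spread}, the same inequality gives
\[
\E_\xi\PP_X(\|X\cdot z\|\le1/q)\le\frac{128}q+\sum_{k\ge1}\frac{64(k+2)}q\cdot2\exp(-k^2\ell^2/2)\le\frac{129}q.
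\]
Here the $k$-th summand accounts for $(k+1)/q<\|X\cdot u\|\le(k+2)/q$. So with probability at least $3/4$ over $\xi$ we also have $\PP_X(\|X\cdot z\|\le1/q)\le516/q$.

The points $z$ with both properties have volume at least $\delta^m$. By Lemma~\ref{lem:volume}, a given $q$ occurs with probability at most
\[
m^{-m+o(m)}(516/q)^{m-2}(q\ell\sqrt m)^m=m^{-m/2+o(m)}.
\]
Summing over $q<2^m$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
Assume the conclusions of Lemmas~\ref{lem:spread} and~\ref{lem:short}. For (i) put $q=\min(\ord u,D)$. If $u$ is $q$-spread, then Lemma~\ref{lem:spread} gives \eqref{eq:regular}. Otherwise some non-zero multiple of $u$ is short, so some multiple $\tilde u$ of $u$ is $D$-spread. Then $\PP_X(X\cdot u=0)\le\PP_X(X\cdot\tilde u=0)\le64/D$.

For (ii) put $q=m\max_j|\lambda_j|$. The point $\lambda/q\in K(M)$ is short, and $q$ annihilates all its multiples. One of them is $D$-spread, so $q\ge D$.
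\end{proof}

We call $M$ \emph{regular} if \eqref{eq:regular} holds for all $u\in K(M)$.

\begin{coro}\label{cor:regular}
A random matrix with $m$ columns and at least $m-2$ rows is regular with probability at least $1-2^{-m+o(m)}$. The row space of a regular matrix of rank less than $m$ contains at most $2^{\eps m+7}$ points of $\{0,1\}^m$.
\end{coro}
\begin{proof}
By Proposition~\ref{prop:kernel}, the first claim follows once we exclude non-zero $u\in K(M)$ supported in a set $S$ of size $s$. If there is such a $u$, the rows restricted to $S$ generate a proper subgroup of $\Z^S$. A proper subgroup misses a unit vector, so it contains at most half of $\{0,1\}^S$.

A subgroup generated by $0/1$-vectors is generated by at most $s+\log_2s!$ of them. Indeed, a maximal independent subset generates a subgroup of index at most $s!$, and each further necessary generator at least halves the index. There are thus $2^{O(s^2\log s)}=2^{o(m)}$ such subgroups, and the probability in question is at most $m^s2^{o(m)}2^{-(m-2)}$.

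For the second claim, take a non-zero real vector orthogonal to the rows. Scale it to have infinite order in $\T^m$ and apply \eqref{eq:regular}.
\end{proof}

\section{The Span of Random $0/1$-Vectors}\label{sec:span}

We keep $\eps$ fixed and let $A$ be a random $(n-1)\times n$ matrix with rows $a_1,\dots,a_{n-1}$ and columns $c_1,\dots,c_n$. Put $L=2^{(1-2\eps)n}$. For large $n$ we have $L\le D_{n-1}$ and $L\le D_n/n$. The group $K(A^T)$ is the character group of the cokernel $\Z^{n-1}/A\Z^n$.

\begin{prop}\label{prop:order}
For large $n$, the probability that $A$ has rank $n-1$ and $K(A^T)$ has an element of order at least $L$ is at most $2^{-(1-7\eps)n}$.
\end{prop}
\begin{proof}
Let $A_j$ be $A$ without its $j$-th column. At a cost of $2^{-n+o(n)}$ in probability, we may assume that $A$ and all $A_j^T$ are regular. If $A$ has rank $n-1$, then $K(A^T)$ is finite. Let $v\in\Z^n$ be a primitive vector with $\sum_jv_jc_j=0$.

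\emph{Step 1: Common divisors with the $v_j$.} For an integer $q<L$, consider the sum of $\prod_j\gcd(z_j,q)$ over all $z\in(\Z/q)^n$ with $Az=0$ and $\PP_X(X\cdot z=0)\le64/q$. Since $\sum_{a\bmod q}\gcd(a,q)\le q\tau(q)$, its expectation is at most
\[
(q\tau(q))^n(64/q)^{n-1}=2^{o(n^2)}
\]
by (F4). The vector $v$ occurs in this sum, because $v/q\in K(A)$ has order $q$ and $A$ is regular. After discarding an event of probability $2^{-\eps n^2/2+o(n^2)}$, we may therefore assume that
\begin{equation}\label{eq:gcd}
\prod_{j=1}^n\gcd(v_j,q)\le2^{\eps n^2/2}\qquad\text{for all }1\le q<L.
\end{equation}
Call an integer $d\ge L$ \emph{admissible} if it is a prime or a product of two positive integers smaller than $L$. For every admissible $d$ there is an index $j$ with $\gcd(v_j,d)\le2^{\eps n}$. This follows from primitivity in the first case, and from \eqref{eq:gcd} for the two factors in the second.

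\emph{Step 2: A condition on one column.} For every $j$ with $\det A_j\ne0$ and every admissible $d$ that occurs as an order in $K(A_j^T)$, fix an element $u_{j,d}$ of that order. We make this choice in terms of $A_j$ alone.

Suppose that $K(A^T)$ has an element of order at least $L$. The least divisor $d\ge L$ of this order is admissible, and it also occurs as an order in $K(A^T)$. Choose $j$ with $g:=\gcd(v_j,d)\le2^{\eps n}$. Since $g<d$ we have $v_j\ne0$, so $\det A_j\ne0$. As $K(A^T)\subseteq K(A_j^T)$, the element $u_{j,d}$ is defined. It annihilates all $c_k$ with $k\ne j$, and hence also $v_jc_j$. It annihilates $dc_j$ as well. Consequently
\begin{equation}\label{eq:column}
c_j\cdot(gu_{j,d})=0.
\end{equation}

\emph{Step 3: The union bound.} Fix $j$ and condition on a non-singular $A_j$ with $A_j^T$ regular. For any admissible $d$ as above and any $1\le g\le2^{\eps n}$, the element $gu_{j,d}$ has order at least $2^{(1-3\eps)n}$. So \eqref{eq:column} has probability at most $64\cdot2^{-(1-3\eps)n}$.

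Each such $d$ divides $\Delta=|\det A_j|\le(n-1)!$, which has at most $n-1$ distinct prime factors. A composite admissible $d$ is at most $4^n$, and the number of divisors of $\Delta$ up to $4^n$ is at most
\[
\sum_{d\mid\Delta}(4^n/d)^\eps\le4^{\eps n}\prod_{k=2}^n(1-k^{-\eps})^{-1}=2^{2\eps n+o(n)}.
\]
Summing over $j$, $d$ and $g$ gives the bound $2^{-(1-6\eps)n+o(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
The conclusion for $n-1$ vectors implies the conclusion for the first $i$ of them, so let $i=n-1$. Since $\eps$ is arbitrary, it suffices to bound the failure probability by $2^{-(1-8\eps)n+o(n)}$. Apply Corollary~\ref{cor:regular} to $A$ and to each set of $n-2$ of its rows. It shows that $A$ is regular of rank $n-1$ outside an event of probability $2^{-(1-\eps)n+o(n)}$. We consider only such $A$.

Let $x=\sum_{k=1}^{n-1}w_ka_k$ be a $0/1$-vector, let $t$ be the number of non-zero $w_k$, and put $s=\lceil n^{1/3}\rceil$. Write $a_n=x$, and let $\sum_{k=1}^n\lambda_ka_k=0$ be the primitive integer relation.

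\emph{Case 1: $t\ge s$ and all $|\lambda_k|<L$.} The square matrix with columns $a_1,\dots,a_n$ violates Proposition~\ref{prop:kernel}~(ii). There are at most $n^{-n/11}2^{n^2}$ such matrices, and each determines $A$. So this case has probability at most $2^nn^{-n/11}$.

\emph{Case 2: $|\lambda_k|\ge L$ for some $k$.} Here we follow the reduction in~\cite{Xie26}. The matrix $A'$ with rows $a_j$, $j\in[n]\setminus\{k\}$, has the same row space as $A$. The point $(\lambda_j/\lambda_k)_{j\ne k}$ lies in $K(A'^T)$, and it has order $|\lambda_k|$ because $\lambda$ is primitive. Thus $A'$ is one of the matrices counted in Proposition~\ref{prop:order}. We can recover $A$ from $A'$, $k$ and $a_k$. Since $A$ is regular, the common row space offers at most $2^{\eps n+7}$ choices for $a_k$. So this case has probability at most $n2^{\eps n+7}2^{-(1-7\eps)n}$.

\emph{Case 3: $t<s$ and $\PP_X(X\cdot w\in\{0,1\})\le\frac12$.} We argue as in~\cite{Odl88}. The $t$ rows in the support of $w$ are independent on some $t$ columns. There are at most $(2n^2)^t$ choices for these rows, these columns and the entries of $x$ in these columns. Once the chosen columns are exposed, $w$ is determined. Each other column $c$ must satisfy $c\cdot w\in\{0,1\}$. So this case has probability at most $\sum_{t<s}(2n^2)^t2^{-(n-t)}=2^{-n+o(n)}$.

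If none of these cases occurs, every $x$ satisfies $\PP_X(X\cdot w\in\{0,1\})>\frac12$. This forces $w_k\in\{0,\pm1\}$ for all $k$, as one sees by conditioning on all coordinates but $X_k$. If $q$ entries equal $-1$, the probability is $\binom{t+1}{q+1}2^{-t}$. It is at most $126/256$ for $t\ge8$, and it exceeds $\frac12$ exactly when $(t,q)$ is one of
\[
(0,0),\ (1,0),\ (2,0),\ (2,1),\ (3,1),\ (4,1),\ (4,2),\ (5,2),\ (6,2),\ (6,3),\ (7,3).
\]
In each case $w_0:=1-(t-2q)$ completes $w$ to a vector of the required form.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix a linear order on the normal vectors of a central arrangement. A \emph{broken circuit} is obtained from a minimal dependent set by deleting its largest element. For every order, $b_i$ is the number of $i$-element sets that contain no broken circuit~\cite{Bry77}. K\"uhne applies this with the binary order~\cite{Kue20}, whereas we average over all orders.

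\begin{defn}
A \emph{pattern} is a vector $w=(w_0,\dots,w_i)\in\{0,\pm1\}^{i+1}$ with coordinate sum $1$ whose \emph{size} $|\supp w|$ is $3$, $5$ or $7$. Let $W_i$ be the set of patterns, and let $G_w$ be the event $X\cdot w\in\{0,1\}$. For $U\subseteq W_i$ put
\[
\gamma(U):=\PP_X\Big(\bigcap_{w\in U}G_w\Big).
\]
Let $\omega(U)$ be the probability that, in a uniform linear order on $[i]\sqcup U$, every $w\in U$ is larger than all elements of $[i]\cap\supp w$. Finally, set
\begin{equation}\label{eq:P}
P_\gamma(i):=\sum_{U\subseteq W_i,\ \gamma(U)=\gamma}(-1)^{|U|}\omega(U).
\end{equation}
\end{defn}

We will use the following observation twice.
\begin{enumerate}
\item[$(\star)$] Condition on some coordinates of $X$. If at least two indices of $\supp w$ stay free, then $G_w$ has conditional probability at most $3/4$. If exactly one index $k$ stays free, this probability is at most $1/2$ unless $\sum_{j\ne k}w_jX_j=(1-w_k)/2$. The latter equation holds with probability at most $1/2$.
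\end{enumerate}

\begin{lemm}\label{lem:sunflower}
For every $\beta>\frac12$ there is an $r$, independent of $i$, such that $\gamma(U)<\beta$ whenever $|U|\ge r$.
\end{lemm}
\begin{proof}
Choose $k\ge2$ with $\frac12+(\frac34)^k<\beta$. At most $35$ patterns share a support. By (F5) and the pigeonhole principle, a large $U$ contains $k$ patterns of equal size whose distinct supports form a sunflower and which agree on its core. Their events $G_w$ are independent once we condition on the core. If each has at least two indices outside the core, then $(\star)$ gives $\gamma(U)\le(\frac34)^k$. Otherwise each has one entry outside the core, and these entries agree because the coordinate sums do. The exceptional equation in $(\star)$ is then the same for all $k$ patterns, so $\gamma(U)\le\frac12+2^{-k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\beta_0\in(\frac12,\beta)$, and let $r$ be given by Lemma~\ref{lem:sunflower} for $\beta_0$. A set $U$ with $|U|<r$ involves fewer than $7r$ indices, so $\gamma(U)\in2^{-7r}\Z$. Hence only finitely many $P_\gamma$ with $\gamma\ge\beta$ are non-zero. Grouping the sets $U$ by the indices in $[i]$ that they involve writes each of these as a fixed rational combination of the $\binom ij$ with $j<7r$. So $P_\gamma$ is a polynomial.

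Choose $a_1,\dots,a_i$ as in Theorem~\ref{thm:span}, and independently choose a uniform linear order on $\{0,1\}^n\setminus\{0\}$. Then $i!\,2^{-in}b_i(\A_n)$ is the probability of the event $\mathcal N$ that the $a_k$ are distinct and non-zero and contain no broken circuit. For $w\in W_i$ put $x_w=\sum_kw_ka_k$, and let
\[
W(a)=\{w\in W_i\mid x_w\in\{0,1\}^n\}.
\]
Every $G_w$ is invariant under complementing all coordinates of $X$, so conditioning on $X_0=0$ does not change $\gamma(U)$. It follows that $\PP(U\subseteq W(a))=\gamma(U)^n$.

Suppose that the conclusion of Theorem~\ref{thm:span} holds. Then the $x_w$ with $w\in W(a)$ are distinct, and they are all the $0/1$-vectors in the span apart from $a_0,\dots,a_i$. So $\{a_1,\dots,a_i\}$ contains a broken circuit if and only if some such $x_w$ is larger than all $a_k$ with $k\in[i]\cap\supp w$. The Bonferroni inequalities give
\[
\Big|\PP(\mathcal N\mid a)-\sum_{U\subseteq W(a),\ |U|<r}(-1)^{|U|}\omega(U)\Big|\le\binom{|W(a)|}r.
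\]
For arbitrary $a$ the left side is $O(n^{7r})$, since $|W_i|=O(n^7)$. Taking expectations, we obtain
\[
\frac{i!\,b_i(\A_n)}{2^{in}}=\sum_{U\subseteq W_i,\ |U|<r}(-1)^{|U|}\omega(U)\gamma(U)^n+O\big(n^{7r}(\beta_0^n+2^{-n+o(n)})\big).
\]
The error is $O(\beta^n)$. The terms with $\gamma(U)<\beta$ also contribute $O(\beta^n)$, because there are $O(n^{7r})$ of them and their bases lie in $2^{-7r}\Z$. The remaining terms sum to $\sum_{\gamma\ge\beta}P_\gamma(i)\gamma^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stirling}]
For fixed $i$, Equation~\eqref{eq:kuehne} writes $b_i(\A_n)$ as a linear combination of the $j^n$ with $1\le j\le2^i$. By Theorem~\ref{thm:main} with $\beta<\frac12+2^{-i}$, the coefficient of $j^n$ is $P_{j/2^i}(i)/i!$ whenever $j>2^{i-1}$. Now substitute $j^n=\sum_{k=1}^j\binom{j-1}{k-1}(k-1)!\,S(n+1,k)$.
\end{proof}

\section{The Polynomials $P_{3/4}$ and $P_{5/8}$}\label{sec:explicit}

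A single pattern of size $3$, $5$ or $7$ has $\gamma=3/4$, $5/8$ or $35/64$, respectively. For a pattern $w=e_a+e_b-e_c$ of size three, the complement of $G_w$ is $B_w=\{X_a=X_b\ne X_c\}$. This event prescribes the parity of $X_j+X_k$ for all $j,k\in\supp w$. We call two patterns of size three \emph{compatible} if their supports share exactly two indices and they prescribe the same parity on this pair.

\begin{prop}\label{prop:classify}
A non-empty set $U\subseteq W_i$ has $\gamma(U)>9/16$ if and only if it is a single pattern of size three, a single pattern of size five, or a compatible pair. A compatible pair has $\gamma(U)=5/8$.
\end{prop}
\begin{proof}
Enlarging $U$ cannot increase $\gamma(U)$. Since $35/64<9/16$, we may ignore patterns of size seven.

\emph{Case 1: $U$ contains a pattern $w$ of size five and another pattern $w'$.} We claim that $\PP_X(G_w\setminus G_{w'})\ge1/16$, which gives $\gamma(U)\le9/16$. If $w'$ has at least two indices outside $\supp w$, then $(\star)$ gives the lower bound $\frac58\cdot\frac14$. If it has one such index, then $(\star)$ gives $(\frac58-\frac12)\cdot\frac12$.

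If $\supp w'\subseteq\supp w$, the event $G_w\setminus G_{w'}$ depends on five coordinates and is invariant under complementation. So it suffices to show that it is non-empty. Suppose that $G_w\subseteq G_{w'}$. Testing $X=e_p$ shows $w'_p\ge0$ for the three indices $p$ with $w_p=1$. Hence an index $q$ with $w'_q=-1$ has $w_q=-1$. Testing $X=e_p+e_q$ now shows $w'_p=1$ for all three $p$. This forces $w'=w$, a contradiction.

\emph{Case 2: All patterns in $U$ have size three.} For distinct $w,w'$ we have $\gamma(\{w,w'\})=\frac12+\PP_X(B_w\cap B_{w'})$. The last probability is $1/16$ if the supports share at most one index, $1/8$ for a compatible pair, and $0$ otherwise.

It remains to exclude three pairwise compatible patterns $w,w',w''$. For these, inclusion-exclusion gives $\gamma=\frac58-\PP_X(B_w\cap B_{w'}\cap B_{w''})$. The three supports have a common index $a$. Let $d'$ and $d''$ be the indices of $w'$ and $w''$ outside $\supp w$. Given $B_w$, the events $B_{w'}$ and $B_{w''}$ amount to prescribing the parities of $X_a+X_{d'}$ and $X_a+X_{d''}$. These conditions are independent if $d'\ne d''$. They coincide if $d'=d''$, because $B_{w'}\cap B_{w''}\ne\emptyset$. So the triple intersection has probability at least $1/16$.
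\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
The empty set gives $P_1=1$. A support of size three carries three patterns, and a support of size five carries ten. A single pattern with $t$ indices in $[i]$ has $\omega=1/(t+1)$. Distinguishing whether the support contains $0$, we find
\[
P_{3/4}(i)=-\frac33\binom i2-\frac34\binom i3=-\frac{i(i-1)(i+2)}8.
\]
In the same way, single patterns contribute $-2\binom i4-\frac53\binom i5$ to $P_{5/8}(i)$.

Any four indices carry $30$ compatible pairs. Indeed, there are six choices for the shared indices, and then one pair with even and four pairs with odd parity. Suppose that the two patterns have $t_1$ and $t_2$ indices in $[i]$, and $t$ such indices together. In an order counted by $\omega$, one of the patterns is the largest of these $t+2$ objects. Therefore
\[
\omega=\frac1{t+2}\Big(\frac1{t_1+1}+\frac1{t_2+1}\Big).
\]
If $0$ is not among the four indices, then $\omega=1/12$. Otherwise $15$ pairs share the index $0$ and have $\omega=2/15$, and the other $15$ have $\omega=7/60$. So compatible pairs contribute $\frac52\binom i4+\frac{15}4\binom i3$. By Proposition~\ref{prop:classify} there are no further terms with $\gamma>9/16$.
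\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chambers}]
From $\chi(\A_n;1)=0$ we get $b_n=b_{n-1}-b_{n-2}+\cdots$ and $R_n=2(b_{n-1}+b_{n-3}+\cdots)$. Since $b_i\le2^{in}/i!$, the sum of all $b_i$ with $i\le n-2$ is $O(n2^{-n})\cdot2^{n(n-1)}/(n-1)!$. This proves the first claim. The displayed formula is the case $\beta=4/7>9/16$.
\end{proof}

\section{Sign Vectors and Threshold Functions}\label{sec:signs}

Consider $r$ random sign vectors in $\R^n$. After changing the signs of vectors and of coordinates, they become $\mathbf1-2(0,a_k)$ for $0\le k<r$. Here $a_0=0$, and $a_1,\dots,a_{r-1}$ are independent and uniform in $\{0,1\}^{n-1}$. The sign vector $\mathbf1-2(0,x)$ lies in their span if and only if $x$ lies in the span of the $a_k$.

\begin{proof}[Proof of Corollary~\ref{cor:signs} (i)]
By Theorem~\ref{thm:span} in dimension $n-1$, the number $p(r,n)$ differs from $\PP(W(a)\ne\emptyset)$ by at most $2^{-n+o(n)}$. The first two Bonferroni inequalities and Proposition~\ref{prop:classify} show that the latter is $3\binom r3(3/4)^{n-1}+O(n^5(5/8)^n)$.
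\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:signs} (ii)]
Threshold functions correspond to the chambers of the arrangement in $\R^{n+1}$ with normals $(1,x)$, $x\in\{0,1\}^n$. As above, $T_n=2(b_n+b_{n-2}+\cdots)$ in terms of its Betti numbers, and only $b_n$ matters at our precision.

The number $n!\,2^{-n^2}b_n$ is the probability that $n$ random normals $(1,a_0),\dots,(1,a_{n-1})$ are distinct and contain no broken circuit in a random order. Reflections of the cube preserve affine dependence, so we may take $a_0=0$. The proof of Theorem~\ref{thm:main} now applies with $i=n-1$, except that the index $0$ takes part in the order. Thus $\omega$ equals $1/4$, $1/6$ and $1/12$ for the three types in Proposition~\ref{prop:classify}. These occur $3\binom n3$, $10\binom n5$ and $30\binom n4$ times. Finally, $\binom{2^n-1}n=(1+O(n^22^{-n}))2^{n^2}/n!$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:signs} (iii)]
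Put $m=n-1$ and use the notation of Section~\ref{sec:kernels}. The sign matrix is singular if and only if the matrix $M$ with rows $a_1,\dots,a_m$ is. A relation among $t$ rows or columns of $M$ gives one among at most $t+1$ rows or columns of the sign matrix.

Suppose first that $M$ is singular and has no relation among at most $s$ rows or columns. If its rank is $m-1$, let $M'$ consist of $m-1$ rows that span the row space. Otherwise let $M'$ consist of $m-2$ such rows. There are at most $m^2$ choices of rows. The matrix $M'$ has a real kernel vector with more than $s$ non-zero entries, and we scale it so that they are all irrational. Unless $M'$ violates Proposition~\ref{prop:kernel}, each omitted row lies in the row space of $M'$ with conditional probability at most $64/D$. If only one row is omitted, it is a combination of at least $s$ rows of $M'$, so $M'$ violates the conclusion of Theorem~\ref{thm:span}. The total probability of this situation is at most
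\[
m^2\big(2m^{-m/11}+(64/D)^2+2^{-m+o(m)}\cdot64/D\big)=O(3^{-n}).
\]

Now consider a minimal relation $\lambda$ among $t\le s+1$ rows of the sign matrix. It is determined up to scaling by $t-1$ columns. As in Case~3 of Section~\ref{sec:span}, the relations that a random column satisfies with probability at most $5/16$ contribute at most $(5/16+o(1))^n$. By (F2) this covers all $t\ge5$. For $t\le4$, normalize $\lambda$ to be positive. Its solutions form an antichain that is closed under negation. So a probability above $5/16$ requires $t\in\{2,4\}$ and the full middle layer, which means that all $|\lambda_k|$ are equal. The same holds for columns.

This leaves $4\binom n2$ events of probability $2^{-n}$ and $16\binom n4$ events of probability $(3/8)^n$. Two distinct row relations, or two distinct column relations, hold together with probability at most $4^{-n}$ by (F1). A row relation and a column relation hold together with probability at most $4^{-(n-4)}$, because they involve disjoint entries outside their common block. The Bonferroni inequalities complete the proof.
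\end{proof}

\end{document}
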